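\documentclass[pre,aps,onecolumn]{revtex4}

\usepackage{amsmath,amssymb}

\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{On Statistics of Brownian Motion in Boltzmann-Grad Gas\\
up to Logarithmic Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Self-diffusion is considered in an equilibrium gas of hard spheres of
diameter $\ep$, with mean free path of order unity. The law of the whole
path of a marked sphere during time $T$ is proved to differ from that of
the Boltzmann-Lorentz jump process by at most $C\ep^ae^{CT}$ in total
variation, uniformly in the volume. In three dimensions any $a<4/7$ is
allowed. Thus the kinetic description holds for a number of collisions of
order $\ln(1/\ep)$, whereas earlier derivations reach $\ln\ln(1/\ep)$. On
these times the walk is asymptotically Gaussian and its diffusivity has no
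1/f noise. The proof rests on an exponential bound for the spreading of a
one-particle perturbation.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{k1}, continuing \cite{k2}, Kuzovlev studied the Brownian motion of
a gas particle in the Boltzmann-Grad limit. He replaced the BBGKY equations
by a solvable model hierarchy. From it he obtained a displacement law with
a power tail, 1/f noise of the diffusivity $D$, and the fourth moment
\begin{equation}
\av{R^4(t)}\approx 12D^2t^2\ln(t/\tau_f), \label{kuz}
\end{equation}
where $\tau_f$ is the mean free time (see also \cite{k3}). He also observed
that after about $\ln N$ collisions the path of one particle depends on the
initial states of all $N$ particles. One would like to know what Newton's
equations themselves give when the number of collisions is of this
logarithmic order.

Rigorous results for hard spheres of diameter $\ep\to0$ disagree with
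(\ref{kuz}), but they cover much shorter times. For any fixed time the
linear Boltzmann (Boltzmann-Lorentz) equation was derived in
\cite{blls,ls}. Bodineau, Gallagher and Saint-Raymond \cite{bgs} let the
number of collisions diverge more slowly than $\ln\ln(1/\ep)$ and obtained
the Wiener process. Foug\`eres \cite{fou} reduced the error in the kinetic
equation to $\exp(-c|\ln\ep|^{1-\alpha})$, for times up to
$(\ln\ln(1/\ep))^{3/4-\alpha}$. For the harder nonlinear problem, Deng,
Hani and Ma \cite{dhm} and their successors \cite{succ} obtain errors that
are powers of $\ep$, again for times at most of order $\ln\ln(1/\ep)$. We
know of no result for the interacting equilibrium gas that goes beyond the
double logarithm. Polynomial times have been reached for frozen scatterers
\cite{lt}, where a collision does not disturb the medium.

In this paper the second logarithm is removed. We control the whole path in
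total variation, with an error that is a power of $\ep$, and uniformly in
the volume. The last point lets us treat the infinite gas of \cite{k1}.

No expansion in collision trees is used. We first show that adding or
removing one particle changes, on average, at most $e^{Ct}$ others, and
that two such perturbations rarely meet (Sec.~III). We then move a ball
through the gas along a path of the Boltzmann-Lorentz process. It absorbs
the particles that hit it and emits one at each of its jumps. While the
resulting perturbations stay apart, the effects of absorption and emission
cancel in the mean (Sec.~IV). Consequences for the statistics of
self-diffusion are drawn in Sec.~V.

Several ideas are borrowed. The use of the invariant measure to reach long
times goes back to \cite{blls}. Comparing a point process with the same
process plus one or two points is the idea behind \cite{bb,lps}. Lemma~1
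resembles the path comparison of Dirichlet forms \cite{ds}, and its weight
$1+v^2$ works as in the $L^1$ stability estimate for the homogeneous
Boltzmann equation \cite{mw}. The exchange of one dynamics for another in
Sec.~IV is of Lindeberg's type. Bounds for a related object, the backward
cluster of a particle, are given in \cite{ps}.

\section{Self-diffusion in finite and infinite gas}

{\bf 1.} Let $d\ge2$. Spheres of unit mass and diameter $\ep\le1/100$ move
on a $d$-dimensional torus of side $\ell\ge1$. The temperature is $1$ and
the activity is $\nu=\ep^{1-d}$. Put $N=\nu\ell^d$. For a one-particle
state $y=(x_y,v_y)$ write
\[
m(dy)=\nu M(v_y)\,dx_y\,dv_y,\qquad M(v)=(2\pi)^{-d/2}e^{-v^2/2},\qquad
w(y)=1+v_y^2 .
\]
A {\it configuration} $\omega$ is a finite set of states whose positions
are at least $\ep$ apart. We identify it with its counting measure, so that
$\omega\pm y$ means adding or removing a particle. Let $\chi(\cdot)$ be the
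indicator of being a configuration. The equilibrium ensemble is the Poisson
process of intensity $m$ conditioned on $\chi=1$.

A {\it history} is a hard-sphere trajectory with finitely many collisions
in finite time, none of them grazing, in which no sphere touches two others
at once. At a collision instant the velocities are the outgoing ones.
Almost every $\omega$ generates a history $\omega_t=\Phi_t\omega$, and
$\Phi_t$ preserves the ensemble (Appendix~A).

The marked sphere has uniform position and Maxwellian velocity. The other
spheres form an independent equilibrium gas, and the pair is conditioned on
absence of overlap. This law is invariant, so the marked velocity $V(t)$ is
Maxwellian at all times. Let $P^{\ep,\ell}_T$ be the law of the
displacement $\mathbf R(t)=\int_0^tV\,ds$, $0\le t\le T$. Since
$\av{|\mathbf R(t)-\mathbf R(s)|^4}\le C|t-s|^4$, these laws are tight. By
the {\it infinite gas}, $\ell=\infty$, we mean any of their limit points as
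$\ell\to\infty$.

{\bf 2.} In the {\it Boltzmann-Lorentz process} the position $X$ moves with
velocity $V$, and $V$ jumps. A jump carries a mark $\zeta=(n,u)$, where $n$
is a unit vector and $u$ is the velocity of the partner. Its rate and its
result are
\[
b(V;d\zeta)=q_+M(u)\,dn\,du,\qquad q=(V-u)\cdot n,\qquad V\to V-qn .
\]
The partner's states before and after the jump are
\[
y^-(\zeta)=(X+\ep n,\,u),\qquad y^+(\zeta)=(X+\ep n,\,u+qn).
\]
The total rate $\Gamma(V)$ is Lipschitz and at most $C(1+|V|)$. We take the
stationary process, with $X(0)$ uniform and $V(0)$ Maxwellian. Its marked
path is denoted by $B$, and the law of its displacement by $P_T^B$.

{\bf 3.} Let $\sigma$ be the volume of the unit ball in $\mathbb R^{d-1}$,
and
\[
\kappa=\sup_v\frac{\sigma}{1+v^2}\int|u-v|\,(1+u^2)M(u)\,du,\qquad
a_d=\frac{(d-1)^2}{d^2-d+1}.
\]
In particular $a_2=1/3$ and $a_3=4/7$.

\medskip\noindent{\bf Theorem.} {\it For each $0<a<a_d$ there is $C=C(d,a)$
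such that for all $\ep\le1/100$, $1\le\ell\le\infty$ and $T>0$,}
\begin{equation}
\sup_A\left|P^{\ep,\ell}_T(A)-P^B_T(A)\right|\le C\ep^a e^{6\kappa T}.
\label{main}
\end{equation}

The total variation distance is lower semicontinuous under weak
convergence, so it is enough to treat finite $\ell$. Below, $C$ never
depends on $\ep$, $\ell$ or $T$.

\section{Spreading of one-particle perturbations}

{\bf 1.} For a measurable pseudometric $\rho$ on configurations define
\[
I(\rho)=\av{\sum_{y\in\omega}w(y)\,\rho(\omega,\omega-y)},\qquad
\rho_t(\eta,\eta')=\rho(\Phi_t\eta,\Phi_t\eta').
\]

\noindent{\bf Lemma 1.} $I(\rho_t)\le e^{2\kappa|t|}I(\rho)$.

\medskip\noindent{\it Proof.} By monotone convergence we may assume that
$\rho$ is bounded. We take $t>0$; negative times are treated in the same
way.

Consider a short step $h$. Up to an error $O(h^2)$, which depends only on
$\ep$, $\ell$ and $\sup\rho$, it suffices to consider the {\it simple}
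configurations of Appendix~A. In them at most one pair can collide during
the step, whether in $\omega$ or in a part of it. Let $y^\circ$ be the
result of free flight of $y$ for time $h$. If $y$ does not collide, then
$\Phi_h(\omega-y)=\Phi_h\omega-y^\circ$.

Suppose that $y$ and $z$ collide and end the step in states $\hat y$,
$\hat z$. With $\eta=\Phi_h(\omega-y-z)$ we have
\[
\Phi_h\omega=\eta+\hat y+\hat z,\qquad \Phi_h(\omega-y)=\eta+z^\circ,\qquad
\Phi_h(\omega-z)=\eta+y^\circ .
\]
Join both of the last two configurations to $\Phi_h\omega$ through $\eta$.
The distance $\rho(\Phi_h\omega,\eta)$ then appears with the weight
$w(y)+w(z)$, which equals $w(\hat y)+w(\hat z)$ by conservation of energy.
In the part with weight $w(\hat y)$ pass through $\eta+\hat z$, and in the
other part through $\eta+\hat y$. This gives
\begin{multline}
w(y)\rho(\Phi_h\omega,\eta+z^\circ)+w(z)\rho(\Phi_h\omega,\eta+y^\circ)\\
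\le w(\hat y)\rho(\Phi_h\omega,\Phi_h\omega-\hat y)
+w(\hat z)\rho(\Phi_h\omega,\Phi_h\omega-\hat z)+\Pi(y,z)+\Pi(z,y),
\label{tri}
\end{multline}
where
\[
\Pi(y,z)=w(y)\,\rho(\eta+z^\circ,\eta)+w(\hat y)\,\rho(\eta+\hat z,\eta).
\]
The first two terms on the right of (\ref{tri}), together with the terms of
the non-colliding particles, make up the sum that defines $I(\rho)$,
evaluated at $\Phi_h\omega$. By invariance they contribute at most
$I(\rho)$.

To average $\sum_{y\ne z}\Pi(y,z)$, apply (\ref{gnz}) to $y$ and $z$. Then
$\eta$ is in equilibrium and $y,z$ are integrated against $m\otimes m$. Of
the constraints we keep only two: that $y$ and $z$ collide as an isolated
pair, and that the arguments of $\rho$ are configurations. For fixed $z$,
the positions $x_y$ that lead to a collision fill a volume at most
$\sigma\ep^{d-1}|v_y-v_z|h$. Hence
\[
\int m(dy)\,w(y)\,\ind\{y\text{ and }z\text{ collide}\}\le\kappa h\,w(z).
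\]
The map $z\mapsto z^\circ$ preserves $m$. So, by (\ref{gnz}) again, the
first term of $\Pi$ contributes at most $\kappa hI(\rho)$. The second term
obeys the same bound after the change of variables
$(y,z)\mapsto(\hat y,\hat z)$, which preserves $m\otimes m$.

Thus $I(\rho_h)\le(1+2\kappa h)I(\rho)+O(h^2)$. Apply this to
$\rho,\rho_h,\rho_{2h},\dots$, in all $t/h$ times, and let $h\to0$.
$\square$

\medskip
{\bf 2.} To detect the meeting of two perturbations, let $F(\eta)$ be the
measure $\eta\otimes\eta$ restricted to pairs of states whose positions are
at most $5\ep$ apart. The diagonal is included. Call two particles
$y,p\in\omega$ {\it linked} on a time interval if at some time $\tau$ in it
\begin{equation}
F(\Phi_\tau\omega)-F(\Phi_\tau(\omega-y))-F(\Phi_\tau(\omega-p))
+F(\Phi_\tau(\omega-y-p))\ne0 . \label{link}
\end{equation}

\noindent{\bf Lemma 2.}
$\displaystyle\Big\langle\sum_{y\ne p}w(y)w(p)\,
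\ind\{y,p\text{ linked on }[-t,t]\}\Big\rangle\le CNe^{4\kappa t}$.

\medskip\noindent{\it Proof.} We treat $[0,t]$; the interval $[-t,0]$ is
similar. Pairs at distance at most $5\ep$ contribute at most
$CN\nu\ep^d\le CN$. Call the other pairs {\it far}, and let $J(t)$ be their
contribution. Then $J(0)=0$.

To estimate $J(t+h)$, again keep only simple configurations. Discard a far
pair in either of two cases:
\begin{itemize}
\item its free flights come within distance $5\ep$ during the step;
\item one of its members collides during the step, and its initial distance
is at most $8\ep$.
\end{itemize}
By (\ref{gnz}), the discarded weight is at most
$CNh(\nu\ep^{d-1}+\nu\ep^d)\le CNh$.

Take a remaining pair. If neither member collides, the left side of
(\ref{link}) vanishes during the step. The pair is linked on $[0,t+h]$
exactly when the far pair $y^\circ,p^\circ$ of $\Phi_h\omega$ is linked on
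$[0,t]$.

Otherwise one member, say $y$, collides with some $z$, while $p$ flies
freely. Initially $z$ is within $2\ep$ of $y$, and each particle moves by
at most $\ep/2$. So $p$ stays farther than $5\ep$ from $y$ and $z$ in all
the trajectories concerned, and the left side of (\ref{link}) again
vanishes during the step. Let $\rho^p(\eta,\eta')$ be $0$ if the function
\[
\tau\mapsto F(\Phi_\tau(\eta+p^\circ))-F(\Phi_\tau\eta),\qquad 0\le\tau\le t,
\]
is the same for $\eta$ and $\eta'$, and $1$ otherwise. Then $y,p$ are
linked on $[0,t+h]$ exactly when
$\rho^p(\Phi_h(\omega-p),\Phi_h(\omega-p-y))=1$.

Apply (\ref{tri}) with $\rho^p$ to the configuration $\omega-p$, and
multiply by $w(p)$. Each term on the right is a weighted indicator that a
far pair is linked on $[0,t]$. The first two terms, together with the
non-colliding pairs, contribute at most $J(t)$. The terms $\Pi$ are
averaged as in Lemma~1, now applying (\ref{gnz}) to $y,z,p$. They give at
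most $2\kappa hJ(t)$ for each of the two orders of the pair. Therefore
\[
J(t+h)\le(1+4\kappa h)J(t)+CNh+O(h^2),
\]
uniformly in $t$. Iterate and let $h\to0$. $\square$

\medskip
{\bf 3.} Perturbations may also be made at different times. A {\it source}
$\alpha=(s,y,\pm)$, $0\le s\le T$, is the insertion or removal of $y$ at
time $s$. It defines, for times both before and after $s$,
\[
\omega^\alpha_\tau=\Phi_{\tau-s}(\omega_s\pm y),\qquad
\Delta^\alpha_\tau=\omega^\alpha_\tau-\omega_\tau .
\]
Let $\mu_s(d\alpha)$ be the measure $\chi(\omega_s+y)\,m(dy)$ on insertions
and the counting measure $\omega_s(dy)$ on removals. Put $w(\alpha)=w(y)$.
Two sources are {\it separated} if, for every $\tau\in[0,T]$, the positions
in the supports of $\Delta_\tau^\alpha$ and $\Delta_\tau^\beta$ are more
than $5\ep$ apart.

\medskip\noindent{\bf Lemma 3.} {\it For $s,t\in[0,T]$,}
\begin{align}
\av{\int\mu_s(d\alpha)\,w(\alpha)\int w\,d|\Delta^\alpha_t|}
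&\le CNe^{2\kappa T},\label{size}\\
\av{\iint\mu_s(d\alpha)\mu_t(d\beta)\,w(\alpha)w(\beta)\,
\ind\{\alpha,\beta\text{ not separated}\}}&\le CNe^{6\kappa T}.\label{meet}
\end{align}

\noindent{\it Proof.} By (\ref{gnz}), invariance and Lemma~1, for any $\rho$
\begin{equation}
\av{\int\mu_s(d\alpha)\,w(\alpha)\rho(\omega_t,\omega^\alpha_t)}
=2I(\rho_{t-s})\le2e^{2\kappa T}I(\rho).\label{use}
\end{equation}
The choice $\rho(\eta,\eta')=\int w\,d|\eta-\eta'|$ gives (\ref{size}).

For (\ref{meet}), let $G_{p,\pm}(\eta)$ be the function
\[
\tau\mapsto F(\Phi_{\tau-t}(\eta\pm p))-F(\Phi_{\tau-t}\eta),\qquad
0\le\tau\le T,
\]
if $\eta\pm p$ is a configuration, and an extra symbol otherwise. Take
\[
\rho(\eta,\eta')=\int m(dp)\,w(p)\,\ind\{G_{p,+}(\eta)\ne G_{p,+}(\eta')\}
+\sum_pw(p)\,\ind\{G_{p,-}(\eta)\ne G_{p,-}(\eta')\}.
\]
In $I(\rho)$, the insertions that overlap the removed particle $y$, and the
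term $p=y$, contribute at most $CN$. By (\ref{gnz}), all the other terms
count linked pairs. Lemma~2 thus gives $I(\rho)\le CNe^{4\kappa T}$.

In view of (\ref{use}), it remains to check that $\beta=(t,p,\pm)$ is
separated from $\alpha$ whenever
$G_{p,\pm}(\omega_t)=G_{p,\pm}(\omega^\alpha_t)$. In that case, for each
$\tau$ there is a configuration $\eta$ with
\[
F(\eta)-F(\omega^\alpha_\tau)-F(\omega^\beta_\tau)+F(\omega_\tau)=0 .
\]
On the diagonal this says that
$\eta=\omega_\tau+\Delta_\tau^\alpha+\Delta_\tau^\beta$. Substituting back,
we get
\[
\Delta_\tau^\alpha(z)\Delta_\tau^\beta(z')
+\Delta_\tau^\beta(z)\Delta_\tau^\alpha(z')=0
\qquad\text{when }|x_z-x_{z'}|\le5\ep .
\]
With $z=z'$ this shows that the two supports are disjoint. If now $z$ is in
the first support and $z'$ in the second, then the second product vanishes
and the first does not. Hence $|x_z-x_{z'}|>5\ep$. $\square$

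\medskip\noindent{\bf Lemma 4.} {\it If $\omega$ and finitely many
$\omega^\alpha$ are histories, and the sources are pairwise separated, then
$\omega+\sum_\alpha\Delta^\alpha$ is a history on $[0,T]$.}

\medskip\noindent{\it Proof.} The incoming velocity of a particle is
determined by the outgoing states within distance $\ep$ of it. So at times
near $\tau$, on either side, the support of $\Delta^\alpha$ lies within
$\ep+o(1)$ of the support of $\Delta^\alpha_\tau$. A ball of radius
$5\ep/4$ meets at most one of these sets. In that ball the sum therefore
coincides with $\omega$ or with one $\omega^\alpha$. The laws of motion can
be checked in such balls and short time intervals, and finitely many of
them cover everything. $\square$

\section{Collisional description of Brownian motion}

We now prove the Theorem. Put $L=\ln(1/\ep)$. We may assume that $\ep$ is
small and $T\le L/6\kappa$, since otherwise (\ref{main}) is trivial. The
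notation $A\lesssim A'$ means $A\le CL^CA'$. Set
\[
\delta=\ep^{a_d},\qquad\theta=\delta^{1/(d-1)},\qquad
\mathcal E=\delta e^{6\kappa T}.
\]
The exponent $a_d$ is chosen so that $\theta^{-1}(\ep/\delta)^{d-1}=\delta$.

\medskip
{\bf 1.} Take an equilibrium gas $\omega$ and an {\it independent}
Boltzmann-Lorentz path $B$. ``The ball'' is the ball of radius $\ep$ around
$X(\tau)$, and ``the sphere'' is its boundary. Two kinds of sources are
attached to $B$:
\begin{itemize}
\item an {\it emission} is the insertion of $y^+(\zeta)$ at a jump of $B$
with mark $\zeta$;
\item a {\it hit} is the removal of a particle $y^-(\zeta)$ of the
unperturbed history $\omega$ at the moment when it enters the ball.
\end{itemize}
Let $k$ and $H=H(\omega)$ be their numbers in $[0,T]$. Since $X(0)$ is
uniform, almost surely all contacts of $\omega$ with the sphere are
transversal, and none occurs at a collision time of $\omega$ or at a jump
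of $B$.

Define an auxiliary gas as follows. It starts from $\omega$ and follows the
hard-sphere dynamics. Each of its particles that enters the ball is
deleted, and $y^+(\zeta)$ is inserted at each jump of $B$. Let
$\Psi_t(\omega)$ be its state at time $t$, before any deletion or insertion
at that time. If the closed ball is initially occupied, or the rule becomes
impossible or singular, $\Psi$ takes a cemetery value from then on. Note
that $\Psi_t$ depends on $B$ only through its past.

\medskip
{\bf 2.} Call $B$ {\it tame} if $k\le L^3$ and all its velocities,
including those of the partners before and after the jumps, are at most
$L$. The {\it trace} of a source $\alpha$ is the closure of the set of
points $(\tau,x)$ with $x$ in the spatial support of $\Delta^\alpha_\tau$.
It is a finite union of segments. The {\it good event} consists of five
conditions.

\begin{itemize}
\item[(a)] $B$ is tame and the closed ball is empty at time $0$. Each
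emitted particle can be added to $\omega_s$, and has $|e|\ge\theta$, where
$e$ is the component of $u-V$ orthogonal to $n$.
\item[(b)] The particle of each source $(s,y,\pm)$ has speed at most $L$.
It has no collision during $[s-\delta,s+\delta]$ in that one of the
histories $\omega$, $\omega^\alpha$ which contains it.
\item[(c)] The times of any two sources differ by more than $\delta$.
\item[(d)] The trace of a source does not meet the sphere at times
$\tau>s+\delta$, nor, for a hit, at times $\tau<s-\delta$.
\item[(e)] Any two sources are separated.
\end{itemize}

By (b), for $|\tau-s|\le\delta$ the difference $\Delta^\alpha_\tau$ is plus
or minus one free particle. Since $L\delta\ll1$, this particle cannot go
round the torus in that time. On the good event
\begin{equation}
\Psi_\tau(\omega)=\omega_\tau+\sum_{\alpha:\ s_\alpha<\tau}\Delta^\alpha_\tau .
\label{sup}
\end{equation}
Indeed, by (e) and Lemma~4 the right side is a history between sources, and
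at each source it gains or loses the prescribed particle. By (b)--(d), near
the sphere it coincides with $\omega$, except during time $\delta$ after a
source, when an emitted particle flies away or a deleted one is missing.
So its only incoming contacts are the hits, and the ball stays empty. The
right side therefore obeys the rule that defines $\Psi$.

Next let $\beta=(t,y,-)$ be a hit, and add $\Delta^\beta_\tau$ to the right
side of (\ref{sup}) for $\tau\le t$. The result is again a history between
sources. By (b)--(d), nothing changes near the sphere before time $t$. The
total signed mass of $\Delta^\beta$ inside the ball is thus constant, and
it is zero just before $t$. So the ball is again empty, and we have
obtained the auxiliary gas started from $\omega_0^\beta$. In particular,
\begin{equation}
\Psi_t(\omega^\beta_0)=\Psi_t(\omega)-y .\label{back}
\end{equation}

\medskip
{\bf 3.} Let $f$ be the indicator of a set of displacement paths. Define
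$U_t(\eta)$ as the value of $f$ on the following path. Before $t$ it
coincides with $B$. After $t$ it is the path of a real sphere that starts
from $(X(t),V(t-))$ among the particles $\eta$. Define $U^\zeta_t(\eta)$ in
the same way, but with starting velocity $V(t-)-qn$ and particles
$\eta+y^+(\zeta)$. Either value is set to $0$ if the data are inadmissible
or the dynamics becomes singular before $T$. Put
\[
g_t(\zeta,\eta)=U^\zeta_t(\eta)-U_t(\eta),\qquad |g_t|\le1 .
\]

On the good event, $U_t(\Psi_t)$ is constant between sources, because there
the ball and the auxiliary gas together obey the true dynamics. At an
emission it jumps by $g_t(\zeta,\Psi_t)$. At a hit by $y=y^-(\zeta)$ the
true dynamics would perform the collision, so that
$U_t(\Psi_t)=U^\zeta_t(\Psi_t-y)$, while the next value is $U_t(\Psi_t-y)$.
The jump is therefore $-g_t(\zeta,\Psi_t-y)$. With (\ref{back}) we obtain,
on the good event,
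\begin{equation}
f(B)-U_0(\omega)=\sum_{\rm emissions}g_t(\zeta,\Psi_t(\omega))
-\sum_{{\rm hits}\ \beta}g_t(\zeta,\Psi_t(\omega^\beta_0)).\label{tel}
\end{equation}

Both sums are defined on the whole probability space, and their means can
be computed exactly. The first mean is
\[
\av{\int_0^Tdt\int b(V(t);d\zeta)\,g_t(\zeta,\Psi_t(\omega))},
\]
because $b$ is the jump rate of $B$ and the integrand depends only on the
past of $B$ and on $\omega$. For the second, fix $B$ and note that
$\omega_0^\beta=\Phi_{-t}(\omega_t-y)$. The flux formula (\ref{flux}) then
gives {\it the same integral}, with the extra factor
$\chi(\omega_t+y^-(\zeta))$.

A given point is within $\ep$ of some particle with probability at most
$C\nu\ep^d=C\ep$. So the two means differ by at most $C\ep T$. For the same
reason $\av{U_0(\omega)}$ differs from $\int f\,dP_T^{\ep,\ell}$ by at most
$C\ep$. Hence
\begin{equation}
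\left|\int f\,dP^B_T-\int f\,dP^{\ep,\ell}_T\right|
\le\av{(1+k+H)\,\ind_{\rm bad}}+C\ep(1+T),\label{red}
\end{equation}
where ``bad'' is the complement of the good event.

\medskip
{\bf 4.} By Appendix~B, $B$ fails to be tame with probability at most
$C\ep^4$. By (\ref{flux}), $\av{H\,|\,B}\le\int_0^T\Gamma\,dt$. Both $k$
and $\int_0^T\Gamma\,dt$ have second moments at most $C(1+T)^2$. So
non-tame paths contribute $\lesssim\ep^2$ to (\ref{red}). From now on we
restrict all averages to tame $B$, and show that the expected number of
violations of each condition is $\lesssim\mathcal E$.

{\it Condition} (a). Overlaps have expected number at most $C\ep(1+T)$.
Emissions with $|e|<\theta$ have expected number at most
$CT\theta^{d-1}=CT\delta$. Emissions that cannot be added to $\omega_s$ are
left out of the counts below.

{\it Condition} (b). By (\ref{one}) and (\ref{gnz}), the expected number of
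violations is
\[
\lesssim\frac1N\av{\sum_{y\in\omega}w(y)\,
\ind\{|v_y|>L\text{ or }y\text{ collides during }[-\delta,\delta]\}} .
\]
This is $\lesssim\delta$ by (\ref{rate}).

{\it Condition} (c). The jump rate is at most $CL$, so pairs of emissions
within time $\delta$ have expected number $\lesssim\delta$. The same holds
for a hit and an emission, by (\ref{flux}). Consider next a hit $\alpha$
that satisfies (b) and has no emission within time $\delta$. Any other hit
within time $\delta$ is made by a different particle, so it is also a hit
of $\omega^\alpha$. Two applications of (\ref{flux}) bound the expected
number of such pairs by $C L^2T\delta$.

{\it Condition} (d). Apply (\ref{one}) to the source, then (\ref{cont}) to
each segment of its trace, and then (\ref{size}). The expected number of
forbidden contacts is
\[
\lesssim\frac{\ep^{d-1}}{N}\iint_{|t-s|>\delta}\frac{ds\,dt}{|t-s|^d}
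\av{\int\mu_s(d\alpha)\,w(\alpha)\int w\,d|\Delta^\alpha_t|}
\lesssim\left(\frac\ep\delta\right)^{d-1}e^{2\kappa T}\le\mathcal E .
\]

{\it Condition} (e). In view of (a) and (c), it is enough to count pairs
with $t-s>\delta$ in which the later source, if it is an emission, has
$|e|\ge\theta$. Apply (\ref{one}) to the earlier source. Apply
(\ref{cont}) or (\ref{emit}) to the later one, and then use (\ref{meet}).
The expected number of non-separated pairs is
\[
\lesssim\frac{\ep^{d-1}}{N\theta}\iint_{t-s>\delta}\frac{ds\,dt}{(t-s)^d}\;
Ne^{6\kappa T}
\lesssim\frac1\theta\left(\frac\ep\delta\right)^{d-1}e^{6\kappa T}=\mathcal E .
\]
Thus the bad event has probability $\lesssim\mathcal E$.

\medskip
{\bf 5.} It remains to control the factor $H$ in (\ref{red}). Call a hit
$\alpha$ {\it isolated} if it satisfies (b) and (d) and has no emission
within time $\delta$. Removing it leaves all other hits unchanged, so
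$H(\omega^\alpha_0)=H(\omega)-1$. We have just shown that the expected
number $\mathcal E'$ of non-isolated hits is $\lesssim\mathcal E$.

Put $h_j=\av{H\,\ind\{H>j\}}$. Since $\int_0^T\Gamma\,dt\le CL^2$, formula
(\ref{flux}) gives
\[
h_j\le\mathcal E'+\av{\sum_{{\rm hits}\ \alpha}\ind\{H(\omega^\alpha_0)\ge j\}}
\le\mathcal E'+CL^2\av{\ind\{H\ge j\}}
\le\mathcal E'+\frac{CL^2}{j}\,h_{j-1}.
\]
For $j\ge2CL^2$ this yields $h_j\le\mathcal E'+h_{j-1}/2$. Also
$h_j\le CL^2$ for every $j$. Hence $h_j\lesssim\mathcal E$ at
$j=\lceil L^3\rceil$.

Since $k\le L^3$, the right side of (\ref{red}) is now
$\lesssim\mathcal E=\ep^{a_d}e^{6\kappa T}$. The powers of $L$ are absorbed
by taking $a<a_d$. The Theorem is proved. $\square$

\section{Statistics of self-diffusion and the question of 1/f noise}

{\bf 1.} Let $R(t)$ and $V_1(t)$ be the projections of the displacement and
the velocity on a fixed direction. Consider first the Boltzmann-Lorentz
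process. Its velocity is a reversible Markov process with a spectral gap
$\gamma>0$ (Appendix~B). Therefore
\[
D=\int_0^\infty\av{V_1(0)V_1(t)}_B\,dt\in(0,\infty),\qquad
\av{R^2(t)}_B=2Dt+O(1).
\]
Functions of the velocity in two time intervals a distance $\tau$ apart
have correlation coefficient at most $e^{-\gamma\tau}$. A joint cumulant is
a polynomial in moments, and it vanishes when its arguments split into two
independent groups. So the joint cumulant of $V_1(t_1),\dots,V_1(t_j)$ is
at most $C_je^{-\gamma\tau}$, where $\tau$ is the largest gap between
consecutive times. Integrating over the times, we see that every cumulant
of $R(t)$ is $O(t)$.

The same argument applies to joint cumulants of increments of $\mathbf R$.
It gives the Gaussian limit of the finite-dimensional distributions under
diffusive scaling, and the bound $\av{|\mathbf R(t)|^4}_B\le Ct^2$ gives
tightness. Thus the rescaled process tends to the Wiener process, as is
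well known.

{\bf 2.} Return to the real gas, finite or infinite. Fix $0<c<a_d/6\kappa$
and put
\[
T_\ep=c\ln(1/\ep).
\]
For $T=T_\ep$ the right side of (\ref{main}) is a positive power of $\ep$,
if $a$ is close enough to $a_d$. In both systems the velocity is
Maxwellian, so $\av{|R(t)|^j}\le C_jt^j$. By the Cauchy-Schwarz inequality,
any moment of fixed order, at times up to $T_\ep$, differs in the two
systems by at most $C_j\ep^{c'}$, with some $c'>0$. The following
statements therefore hold uniformly in $1\le\ell\le\infty$.

(i) If $\tau_\ep\to\infty$ and $\tau_\ep\le T_\ep$, then
$\mathbf R(\tau_\ep s)/\sqrt{2D\tau_\ep}$, $0\le s\le1$, converges in law
to the standard Wiener process.

(ii) For $1\le t\le T_\ep$ each cumulant of $R(t)$ is $O(t)$, and
\begin{equation}
\av{R^{2j}(t)}=(2j-1)!!\,(2Dt)^j\left[1+O(1/t)\right].\label{mom}
\end{equation}
In particular $\av{R^4(t)}=12D^2t^2+O(t)$. The logarithm in (\ref{kuz}) is
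absent.

(iii) Fluctuations of the diffusivity are measured by the squared
increments $Q_j=(R(j+1)-R(j))^2$. Within the time $T_\ep$,
\[
|{\rm Cov}(Q_i,Q_j)|\le Ce^{-\gamma|i-j|}+C\ep^{c'} .
\]
So for any record of length $1\le J\le T_\ep$ and any frequency $\phi$,
\[
\frac1J\av{\Big|\sum_{j=0}^{J-1}\left(Q_j-\av{Q_j}\right)e^{ij\phi}\Big|^2}\le C .
\]
The power spectrum is bounded uniformly in $\ep$ and $J$, and has no 1/f
growth at the frequencies that such a record resolves.

\section{Resume}

The path of a sphere in an equilibrium hard-sphere gas follows the
Boltzmann-Lorentz process for $c\ln(1/\ep)$ mean free times, with an error
that is a power of $\ep$, in any volume. On these times the walk obeys the
central limit theorem together with all its moments. The anomalies found in
\cite{k1} are thus properties of the model hierarchy used there, and the
hard-sphere gas does not show them on these times.

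The result has limits. It concerns hard spheres in the grand canonical
ensemble, and it does not include the supremum-norm estimates of
\cite{bgs,fou}. It says nothing about times much longer than $\ln(1/\ep)$,
when a single perturbation may fill its surroundings and Lemma~3 ceases to
be useful. In particular, the times of order $N$ discussed in \cite{k1},
and diffusion at fixed density, remain out of reach.

\appendix

\section{Basic identities}

{\bf 1.} We use Alexander's theorem \cite{alex}: for each number of
spheres, Lebesgue-almost every configuration generates a history for all
real times, and the flow preserves Lebesgue measure. Since energy is
conserved, the equilibrium ensemble is invariant. On the exceptional
invariant null set we let $\Phi_t$ be the identity.

The definition of the ensemble gives directly the Georgii-Nguyen-Zessin
identity \cite{nz}. For $\varphi\ge0$ and a sum over distinct particles,
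\begin{equation}
\av{\sum_{y_1,\dots,y_j\in\omega}\varphi\Big(\omega-\sum y_i;\,y_1,\dots,y_j\Big)}
=\av{\int\chi\Big(\omega+\sum y_i\Big)\,\varphi(\omega;y_1,\dots,y_j)
\prod m(dy_i)} .\label{gnz}
\end{equation}
In particular $\omega^\alpha$ is a history for $\mu_s$-almost every source,
almost surely.

{\bf 2.} Let $\bar v=(\sum_{y\in\omega}v_y^2)^{1/2}$. It bounds all speeds
at all times, in $\omega$ and in any part of it. Call $\omega$ {\it simple}
for the step $h$ if $2h\bar v\le\ep$ and at most one pair is at distance
$\le\ep+2h\bar v$. Only this pair can collide during the step, and only
once. Two distinct close pairs confine two relative positions to shells of
thickness $2h\bar v$. Hence, at fixed $\ep$ and $\ell$, the non-simple
configurations have weight $O(h^2)$, even after multiplication by any
polynomial in $\bar v$ and the number of particles.

Divide $[-\delta,\delta]$ into steps $h$. By (\ref{gnz}), the weighted
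number of particles that collide in one step has mean at most
$CNh+O(h^2)$. Summing and letting $h\to0$, we get
\begin{equation}
\av{\sum_{y\in\omega}w(y)\,\ind\{y\text{ collides during }[-\delta,\delta]\}}
\le CN\delta .\label{rate}
\end{equation}

{\bf 3.} For a fixed piecewise linear path $X$, and $\varphi\ge0$,
\begin{equation}
\av{\sum_{{\rm hits}\ (t,\zeta)}\varphi(t,\zeta,\omega_t-y^-(\zeta))}
=\av{\int_0^Tdt\int b(V(t);d\zeta)\,\chi(\omega_t+y^-(\zeta))\,
\varphi(t,\zeta,\omega_t)} .\label{flux}
\end{equation}
To see this, divide $[0,T]$ into dyadic intervals. Count only the hits
whose particle has flown freely since the beginning $t_0$ of the current
interval. The other particles then move as if it were absent. Apply
(\ref{gnz}) at time $t_0$, and change variables from the position of the
particle to $(t,n)$. The Jacobian is $\ep^{d-1}q$, and $\nu\ep^{d-1}=1$.
This gives (\ref{flux}) with $\chi$ replaced by the indicator that the
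backward free flight of $y^-(\zeta)$ to time $t_0$ touches no particle of
$\omega$. As the partition is refined, monotone convergence gives
(\ref{flux}). By linearity it also holds for bounded $\varphi$.

\section{Estimates for the Boltzmann-Lorentz process}

{\bf 1.} {\it Tameness.} By stationarity, some velocity exceeds $L$ with
probability at most $C(1+T)e^{-L^2/4}$. Until this happens the jump rate is
at most $CL$, so the number of jumps is dominated by a Poisson variable of
mean $CL^2$. Hence $B$ is tame with probability at least $1-C\ep^4$. The
bound on $\av{k^2}$ used in Sec.~IV holds because $k-\int\Gamma\,dt$ is a
martingale.

{\bf 2.} {\it One source.} Fix the history $\omega$. Let $\varphi\ge0$
depend on a source $\alpha=(s,y,\pm)$ and on $B$, but for an emission only
on the part of $B$ after $s$. Then
\begin{equation}
\av{\ind_{\rm tame}\sum_\alpha\varphi}\lesssim
\frac1N\int_0^Tds\int\mu_s(d\alpha)\,w(\alpha)\int dn\,
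\av{\ind_{\rm tame}\,\varphi}_{X(s)=x_y-\ep n}.\label{one}
\end{equation}
The last average is over the stationary process translated to the indicated
point. For an emission, tameness on the right is required only after $s$.

For hits, fix the shape $X-X(0)$ and a particle of $\omega$, and change
variables from $X(0)$ to $(s,n)$. The uniform measure becomes
$\ell^{-d}\ep^{d-1}q\,ds\,dn=N^{-1}q\,ds\,dn$. For emissions, a collision
preserves $M(V)M(u)\,dV\,du$. In terms of the emitted state $y$ and the
outgoing velocity $V'$, their intensity is therefore
\[
N^{-1}\,((v_y-V')\cdot n)_+\,ds\,m(dy)\,dn\,M(V')\,dV',
\]
and the process continues from $V'$. In both cases the normal relative
speed is at most $L+|v_y|\le2Lw(y)$ on tame paths. This proves (\ref{one}).

{\bf 3.} {\it Dispersion.} For $0<t\le T$ there is a measure $\pi_t$ on
$\mathbb R^d$, of mass $\lesssim1$, such that for $\varphi\ge0$
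\begin{equation}
\av{\ind_{{\rm tame\ on}\ [0,t]}\;\varphi(\mathbf R(t),V(t))}
\le\int\pi_t(d\xi)\int_{|v|\le L}M(v)\,\varphi(\xi+tv,v)\,dv .\label{disp}
\end{equation}
Describe the path by $v=V(t)$ and by the collection $\Theta$ of the number
of jumps, their times, their normals, and the differences $u_i-V(0)$.
Changing $v$ at fixed $\Theta$ is a Galilean shift of all velocities. So
$\mathbf R(t)=\xi(\Theta)+tv$, and the change of variables has unit
Jacobian. The density of $(v,\Theta)$ is
\[
A(v,\Theta)=M(V(0))\prod_i(q_i)_+M(u_i)\,\exp\Big(-\int_0^t\Gamma(V)\,ds\Big).
\]
On a tame path, a shift by at most $L^{-4}$ changes $A(v,\Theta)/M(v)$ by a
bounded factor. Indeed, the $q_i$ do not change, there are at most $L^3+2$
Maxwellian factors with arguments at most $L$, and $\Gamma$ is Lipschitz.
Averaging over such shifts gives
\[
\frac{A(v,\Theta)}{M(v)}\le CL^{4d}\int_{|v'|\le L+1}
\frac{A(v',\Theta)}{M(v')}\,dv' .
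\]
By stationarity $\int A(v',\Theta)\,d\Theta=M(v')$, so the integral of the
right side over $\Theta$ is $\lesssim1$. Its image under $\xi(\Theta)$ is
the required measure $\pi_t$.

{\bf 4.} {\it A second point on the path.} Fix $X(s)$ and keep only tame
paths. The map $v\mapsto\xi+tv$, $|v|\le L$, covers a point of the torus at
most $C(1+LT)^d\lesssim1$ times. So by (\ref{disp}) and stationarity,
$X(t)$ has density $\lesssim|t-s|^{-d}$, for $t$ on either side of $s$.

Let $p(t)$ be a given piecewise free trajectory. A contact of $p$ with the
sphere during $[t,t+h]$ confines $X(t)$ to a shell of volume at most
$C\ep^{d-1}(L+|v_p|)h$, for small $h$. Summing over a fine partition of
time and using Fatou's lemma, we get
\begin{equation}
\av{\text{number of contacts with }p\text{ in }dt}
\lesssim\ep^{d-1}|t-s|^{-d}\,w(p(t))\,dt .\label{cont}
\end{equation}

For emissions with $|e|\ge\theta$ at times $t>s$ we claim that
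\begin{equation}
\av{\text{number of emissions in }dt\,dy}
\lesssim\theta^{-1}\ep^{d-1}(t-s)^{-d}\,dt\,m(dy).\label{emit}
\end{equation}
Put $\tau=t-s$, use (\ref{disp}) with $X(s)$ absorbed into $\xi$, and write
the partner's velocity as $u=v+e-qn$. The emitted state is
\[
x_y=\xi+\tau v+\ep n,\qquad v_y=v+e .
\]
The weight satisfies $M(v)M(u)=M(v-qn)M(v_y)\le M(v_y)$, and the integral
of $q\,dq$ over $0<q\le2L$ is $\lesssim1$. At fixed $(n,e)$, replace $v$ by
$x_y$. This gives a factor $\lesssim\tau^{-d}$, and on each sheet over the
torus
\[
v_y=(x_y-\xi)/\tau+z,\qquad z=e-(\ep/\tau)\,n .
\]
Here $e$ ranges over the hyperplane orthogonal to $n$. The image of
$dn\,de$ under the map to $z$ has density
\[
\int dn\;\delta_{\rm Dirac}(z\cdot n+\ep/\tau)
=|S^{d-2}|\,\frac{|e|^{d-3}}{|z|^{d-2}}\le\frac{C}{|e|}\le\frac C\theta ,
\]
where $|e|^2=|z|^2-(\ep/\tau)^2$. Since
$M(v_y)\,dx_y\,dv_y=\ep^{d-1}m(dy)$, this proves (\ref{emit}).

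{\bf 5.} {\it Spectral gap.} This fact is classical, and a short proof is
as follows. The velocity process is reversible with respect to $M$. Its
Dirichlet form is
\[
\frac14\int dn\,\av{|r-r'|\left(\varphi(v_\perp+rn)
-\varphi(v_\perp+r'n)\right)^2},
\]
where $r,r'$ and $v_\perp\perp n$ are independent standard Gaussians. A
third Gaussian $r''$ lies at least $1/4$ from both $r$ and $r'$ with
probability more than $1/2$. Inserting it between them shows that the
average is at least a constant times the mean conditional variance of
$\varphi$ along $n$. Write the integral over $n$ as an average over
orthonormal frames. In each frame these $d$ variances sum to at least
${\rm Var}\,\varphi$, by the Efron-Stein inequality. So the form is at
least $\gamma\,{\rm Var}\,\varphi$ with some $\gamma>0$.

\end{document}
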